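\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Bores of arbitrary strength in the full water wave problem\\ with eddy viscosity}
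\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider steady bores in two-dimensional irrotational flow under gravity, subject to the depth-averaged viscous force
\[
f=\eta^{-1}\partial_x(\nu\eta\,\partial_x\bar u).
\]
Here $\eta$ is the depth and $\bar u$ the mean horizontal velocity. No long-wave or small-amplitude approximation is made. We prove that for every $\nu>0$ and every Froude number $F>1$ there is a smooth bore, joining two uniform streams related by B\'elanger's jump conditions. The profile equation is nonlocal and quasilinear, and it is ill-posed as an evolution in $x$. We therefore use the Bernoulli head as a Lyapunov function on the set of bounded solutions, and force a heteroclinic by an index count. Estimates for holomorphic functions exclude stagnation and overturning. As $\nu\to0$, weak bores become slowly modulated trains of inviscid waves, whereas for $F\geq2.3$ a definite amount of energy is lost within a bounded distance and the slope blows up.
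\end{abstract}

\paragraph{\footnotesize 2020 Mathematics Subject Classification.}
{\footnotesize Primary: 76B15, 35R35; Secondary: 35C07, 47H11.}

\section{Introduction}

A bore is a travelling transition between two uniform streams of different depth. Conservation of mass and momentum determines one stream in terms of the other, and Rayleigh \cite{Ra} observed that energy must then be lost in the transition. A single layer of ideal fluid therefore has no smooth bores, and a description of their interior has to include dissipation. Experiments going back to Favre \cite{Fa} show two regimes: weak bores trail a long train of waves, and strong bores break at the front. Benjamin and Lighthill \cite{BL} explained this by letting the Bernoulli head decrease while the flux and the flow force stay fixed.

Existence theorems supporting this picture have been confined to long-wave regimes. Here we prove such theorems for the full equations of irrotational flow,
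\[
\partial_t\bu+\bu\cdot\nabla\bu+\nabla P=(f,-g),\qquad \operatorname{div}\bu=\operatorname{curl}\bu=0,\qquad 0<y<\eta(t,x),
\]
with velocity $\bu=(u,v)$, a flat bed and a free surface. We treat two dissipative mechanisms, and concentrate on the first.

\begin{example}[Eddy viscosity]\label{ex:eddy}
Let $P=0$ on the surface, and let
\[
f=\eta^{-1}\partial_x(\nu\eta\,\partial_x\bar u),\qquad \bar u=\eta^{-1}\int_0^\eta u\dd y .
\]
This is the viscous term of the Saint-Venant system \cite{GP}. It is Galilean invariant, conserves momentum, creates no vorticity, and dissipates energy at the rate $\nu\int\eta\bar u_x^2\dd x$. Closures of this type represent breaking in Boussinesq models \cite{Ke} and in fully nonlinear potential flow models \cite{Pa}.
\end{example}

\begin{example}[Surface drag]\label{ex:drag}
Let $f=0$, and let the surface pressure be a positive multiple of $\partial_t\eta$. This damping is used for floating plates \cite{RP} and for the stabilisation of water waves \cite{Al}. A wave moving to the left satisfies, in its own frame,
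\[
\nu\eta_x+\tfrac12q^2+g\eta=\mathrm{const},
\]
where $\nu>0$ and the surface speed $q$ depends nonlocally on $\eta$.
\end{example}

For long-wave models the profile solves an ordinary differential equation, and bores can be found in the phase plane. See \cite{Jo,BS} for the Korteweg--de Vries--Burgers equation and \cite{BMT} for a dissipative Boussinesq system.

For the full equations this method is not available. Bores between \emph{two} ideal fluids need no dissipation. They have been constructed at small amplitude \cite{AT} and continued globally \cite{CWW}, the latter by exploiting monotonicity. For a single layer, Stevenson and Tice \cite{ST} constructed Navier--Stokes bores on an incline when the layer is sufficiently shallow, by perturbing orbits of a limiting differential equation. To our knowledge, no single-layer bore has been constructed for the full equations outside a long-wave regime.

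Our approach takes its main idea from Bakker and van den Berg \cite{BB}. They study fronts of $u'+\Phi(u)=0$, where $\Phi$ is a nonlocal formal gradient and there is no phase space. A Lyapunov function, obtained from translation invariance as in \cite{BSch}, makes every nonconstant bounded solution a heteroclinic. Such a solution must exist when the indices of the constant solutions do not match the index of the whole problem. Example \ref{ex:drag} has exactly this form, and Example \ref{ex:eddy} turns out to have the same structure. The theorems of \cite{BB} do not apply, since they concern semilinear equations with convolution operators. We replace their homology by a degree, and supply the a priori estimates which a free boundary requires.

\subsection{Outline of main results}

We choose units in which gravity and the flux equal $1$. The uniform stream of depth $d$ then has Froude number $d^{-3/2}$, and its flow force and head are
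\[
s(d)=\frac1d+\frac{d^2}2,\qquad b(d)=d+\frac1{2d^2}.
\]
For $S>3/2$ the equation $s(d)=S$ has two roots $d_-<1<d_+$. We write $F=d_-^{-3/2}$. The map $S\mapsto F$ is a bijection from $(3/2,\infty)$ onto $(1,\infty)$.

\paragraph{Gradient-like structure.}
Steady flows in Example \ref{ex:eddy} conserve the flow force $S$, viscous stress included. They also have a head $\cL$, which depends on the flow across an entire cross section and satisfies
\[
\cL_x=-\nu\eta_x^2/\eta^3 .
\]
Hence every nonconstant solution with suitable bounds runs from $d_-$ to $d_+$.

\paragraph{Forcing theorem.}
In a periodic channel, the stream $d_-$ has nonzero index. A sufficiently strong localised forcing destroys all solutions. In between there must be a solution which has the critical depth $1$ at a point far from the forcing, and we let the period tend to infinity. The main work is to show that, for fixed $\nu$, these flows stay away from stagnation and from vertical tangents, however large $F$ is. The outcome is the following result (Theorem \ref{thm:existence}).

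\begin{theorem*}
For every $\nu>0$ and every $F>1$, the equations of Example \ref{ex:eddy} have a smooth steady solution with $u>0$, which converges to the uniform streams of depth $d_\pm$ as $x\to\pm\infty$.
\end{theorem*}

The corresponding result for Example \ref{ex:drag} is Theorem \ref{thm:drag}.

\paragraph{Undular and breaking bores.}
The total loss of head is independent of $\nu$. The way in which it is lost as $\nu\to0$ separates the two observed regimes (Theorems \ref{thm:weak} and \ref{thm:strong}).

\begin{theorem*}
There is $F_0>1$ such that the following holds for all bores of Example \ref{ex:eddy} as $\nu\to0$.
\begin{enumerate}
\item If $1<F\leq F_0$, the slope stays bounded. Near the point where $\cL$ takes any given value in $(b(d_+),b(d_-))$, the bore converges along a subsequence to a nontrivial inviscid wave.
\item If $F\geq2.3$, a fixed amount of head is lost over a bounded distance, and $\sup|\eta_x|\geq c\nu^{-1/2}$.
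\end{enumerate}
\end{theorem*}

\paragraph{Limitations.}
Both mechanisms are closures for potential flow, and we do not treat the Navier--Stokes equations. The surface remains a graph, so breaking refers to concentration of the dissipation and not to overturning. We do not address uniqueness, stability, or the limit $\nu\to0$ for $F_0<F<2.3$.

\paragraph{Outline of the paper.}
Section \ref{sec:setup} reduces the problem to a boundary condition for one holomorphic function. Section \ref{sec:functional} turns its periodic version into a compact fixed point problem. The a priori estimates are derived in Section \ref{sec:estimates}. Section \ref{sec:hetero} contains the gradient-like dichotomy and the existence theorem. The inviscid limit is studied in Section \ref{sec:limit}, and surface drag in Section \ref{sec:drag}.

\section{Problem setup}\label{sec:setup}

Until Section \ref{sec:drag} we work with Example \ref{ex:eddy}.

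\subsection{Steady flows}

A steady flow with unit flux has $\bar u=1/\eta$. It solves
\begin{equation}\label{eq:steady}
\begin{aligned}
&\bu\cdot\nabla\bu+\nabla P=(f,-1),\quad u_x+v_y=0,\quad u_y=v_x &&\text{for }0<y<\eta,\\
&v=0&&\text{for }y=0,\\
&v=u\eta_x,\quad P=0&&\text{for }y=\eta,
\end{aligned}
\end{equation}
with $\int_0^\eta u\dd y=1$ and $f=-\eta^{-1}(\nu\eta_x/\eta)_x$.

\begin{definition}[Bores]
A bore is a smooth solution of \eqref{eq:steady} such that $\eta$ and $\bu$ are bounded together with all their derivatives, $\inf\eta>0$, $\inf u>0$, and $(\eta,\bu)$ converges uniformly to two different uniform streams as $x\to-\infty$ and $x\to\infty$.
\end{definition}

Let $q=|\bu(x,\eta(x))|$ and $I=\int_0^\eta(u^2-v^2)\dd y$.

\begin{lemma}\label{lem:reduction}
Suppose $(\eta,\bu)$ is smooth and satisfies those conditions in \eqref{eq:steady} which do not involve $P$. Then there is a pressure solving \eqref{eq:steady} if and only if, for some constant $S$,
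\begin{equation}\label{eq:force}
\nu\frac{\eta_x}{\eta}+\frac12\big(\eta^2+\eta q^2+I\big)=S .
\end{equation}
\end{lemma}

\begin{proof}
The momentum equations say that $P+\frac12|\bu|^2+y$ is a function of $x$ alone, with derivative $f$. A pressure vanishing on the surface thus exists precisely when $(\eta+\frac12q^2)_x=f$. The form $(u^2-v^2)\dd y-2uv\dd x$ is closed and vanishes along the bed, so $I_x=-q^2\eta_x$. Consequently $\eta(\eta+\frac12q^2)_x=\frac12(\eta^2+\eta q^2+I)_x$, and the claim follows.
\end{proof}

For a uniform stream, \eqref{eq:force} reads $s(d)=S$. A bore therefore has $S>3/2$, and its limits have depths $d_-$ and $d_+$. From $s(d_-)=s(d_+)$ one obtains the relations of B\'elanger and Rayleigh,
\begin{equation}\label{eq:jump}
\frac{d_+}{d_-}=\frac{\sqrt{1+8F^2}-1}{2},\qquad b(d_-)-b(d_+)=\frac{(d_+-d_-)^3}{4d_-d_+}>0 .
\end{equation}

\subsection{Conformal variables}

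We use the classical variables of Levi-Civita and Nekrasov; see \cite{To}. Let $\Sigma=\{\zeta=\phi+i\psi:0<\psi<1\}$. The lines $\psi=0,\frac12,1$ are called the bed, the midline and the top. Primes denote derivatives in $\phi$ or $\zeta$.

\begin{definition}[Admissible functions]
A function is admissible if it is bounded and holomorphic in $\Sigma$, continuous on $\overline\Sigma$, and real on the bed.
\end{definition}

Given an admissible $\Omega$, let $\tau+i\theta$ be its trace on the top, let $q=e^{-\tau}$, and let $z=X+iY$ be a primitive of $e^\Omega$ which is real on the bed. Put
\[
w(\phi)=Y(\phi,1)=\int_0^1\re e^{\Omega}\dd\psi,\qquad I(\phi)=\int_0^1\re e^{-\Omega}\dd\psi .
\]
The Cauchy--Riemann equations give
\begin{equation}\label{eq:wI}
w'=e^\tau\sin\theta,\qquad I'=-e^{-\tau}\sin\theta=-q^2w'.
\end{equation}

If $\sup|\theta|<\pi/2$, then $\re z'$ is bounded below by a positive constant on the convex set $\Sigma$. Hence $z$ maps $\Sigma$ conformally onto the region between the real axis and a graph $y=\eta(x)$. The field $u-iv=e^{-\Omega}$ is then irrotational and incompressible, has unit flux and $\inf u>0$, and is tangent to the boundary. Conversely, every bore arises in this way, with $\zeta$ its complex potential.

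On the surface we have $\eta=w$ and $\eta_x=\tan\theta$. The two definitions of $I$ agree, because the closed form in Lemma \ref{lem:reduction} equals $\im(e^{-\Omega}\dd\zeta)$. Thus \eqref{eq:force} becomes
\begin{equation}\label{eq:B}\tag{B}
\frac{\nu\tan\theta}{w}+\frac12\big(w^2+wq^2+I\big)=S,\qquad|\theta|<\frac\pi2 .
\end{equation}
Note that $|\theta|<\pi/2$ implies $w>0$ and $I>0$.

\subsection{The forced periodic problem}

Fix $S>3/2$, $\nu>0$ and a period $L$. We write $\cX=H^1(\R/L\Z)$.

\begin{hypothesis}[$\chi$]
The function $\chi$ is smooth and $L$-periodic, with $0\leq\chi\leq1$ and $|\chi'|\leq1$.
\end{hypothesis}

\begin{definition}[Periodic solutions]
Let $0\leq\lambda\leq1$. A periodic solution is an $L$-periodic admissible $\Omega$ with $\tau\in\cX$ which satisfies \eqref{eq:B} with $S$ replaced by $S_\lambda=(1-\lambda\chi)S$.
\end{definition}

Solving for $\theta$, we can write the forced equation as
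\begin{equation}\label{eq:RH}
\theta=\Theta(\tau-\kappa,h),\qquad\Theta(r,h)=\arctan\big(h-e^{-2r}\big),
\end{equation}
where
\begin{equation}\label{eq:hk}
h=\frac w\nu\Big(S_\lambda-\frac{w^2}2-\frac I2\Big),\qquad\kappa=\log\frac{w}{\sqrt{2\nu}} .
\end{equation}
Since $e^{-2r}\leq\max(h,0)+|h-e^{-2r}|$, we have
\begin{equation}\label{eq:Theta}
0<\partial_r\Theta\leq1+2\max(h,0),\qquad0<\partial_h\Theta\leq1 .
\end{equation}

\section{Functional properties}\label{sec:functional}

\subsection{Harmonic functions on the strip}

Let $\omega(\phi)=1/(2\cosh\pi\phi)$, and define
\[
\|g\|_p=\sup_{\phi_0\in\R}\Big(\int_\R\omega(\phi-\phi_0)|g(\phi)|^p\dd\phi\Big)^{1/p}.
\]
This norm is equivalent to the supremum of the $L^p$ norms over unit intervals. A bounded harmonic function $H$ on $\Sigma$ which is continuous on $\overline\Sigma$ obeys the Poisson formula
\begin{equation}\label{eq:Poisson}
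H(\phi_0,\tfrac12)=\int_\R\omega(\phi-\phi_0)\big(H(\phi,0)+H(\phi,1)\big)\dd\phi .
\end{equation}
As $\int\omega=\frac12$, this has the following immediate consequence.

\begin{lemma}\label{lem:sector}
Let $H$ be as above. Suppose $|H|\leq M$ on the bed and the midline, and $H\geq g_1-g_2$ on the top, where $g_1,g_2\geq0$. Then $\|g_1\|_1\leq\|g_2\|_1+2M$.
\end{lemma}

An admissible function extends by reflection to $|\psi|<1$, with real part even in $\psi$. On each horizontal line its real part is therefore the convolution of its trace on the top with a probability density. On the bed this density is $1/(2\cosh(\pi\phi/2))$. In particular, for admissible $\Omega$,
\begin{equation}\label{eq:bedtop}
\sup_{\phi\in\R}|\tau(\phi)-\Omega(\phi)|\leq C\sup_{|\phi_1-\phi_2|\leq1}|\tau(\phi_1)-\tau(\phi_2)| .
\end{equation}

Each $\tau\in\cX$ determines a unique periodic admissible $\Omega$. Fourier expansion gives
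\[
\theta=\cH\tau,\qquad w=\cK(e^\tau\cos\theta),\qquad I=\cK(e^{-\tau}\cos\theta),
\]
where $\cH$ and $\cK$ are the multipliers with symbols $i\tanh k$ and $k^{-1}\tanh k$. Let $\Pi$ be the orthogonal projection onto the constants. The operator $\cH$ is skew-adjoint, and $\Pi-\cH$ is invertible on $L^2(\R/L\Z)$ and on $\cX$.

\subsection{A nonlinear Riemann--Hilbert problem}

We first solve a modification of \eqref{eq:RH} with $h$ and $\kappa$ frozen.

\begin{lemma}\label{lem:solve}
For $h,\kappa\in\cX$, the map
\[
N(\sigma)=\Pi\sigma+\Theta(\sigma-\kappa,h)-\cH\sigma
\]
is a bijection of $\cX$. Moreover, $N^{-1}(r)$ depends smoothly on $(r,h,\kappa)\in\cX^3$.
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|$ is the $L^2$ norm over a period, and constants may depend on $L$. Let $0\leq a\leq A$ be measurable, and let $r=(\Pi+a-\cH)\sigma$. Pairing with $\sigma$ gives $\|\Pi\sigma\|^2+\int a\sigma^2\leq\|r\|\|\sigma\|$. Hence
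\[
\|\sigma\|\leq C\|(\Pi-\cH)\sigma\|\leq C\big(\|r\|+\|a\sigma\|\big)\leq C\|r\|+C\|r\|^{1/2}\|\sigma\|^{1/2},
\]
so that
\begin{equation}\label{eq:coercive}
\|\sigma\|\leq C_A\|(\Pi+a-\cH)\sigma\| .
\end{equation}
If $a,\sigma\in\cX$, we apply \eqref{eq:coercive} to $\sigma'$ and find $\|\sigma'\|\leq C(\|r'\|+\|a'\|\|\sigma\|_{L^\infty})$. By interpolation, $\|\sigma\|_\cX\leq C\|r\|_\cX$. The same bound holds for $ta$, uniformly in $0\leq t\leq1$. The method of continuity shows that $\Pi+a-\cH$ is invertible on $\cX$.

By \eqref{eq:Theta}, the derivative of the smooth map $N$ has this form. Thus $N$ is a local diffeomorphism, and its range is open. Again by \eqref{eq:Theta}, we have $N(\sigma_1)-N(\sigma_2)=(\Pi+a-\cH)(\sigma_1-\sigma_2)$ with $0\leq a\leq A$, where $A$ depends only on $h$. So $N$ is injective, and its inverse is Lipschitz in $L^2$. Differentiating $N(\sigma)$ in $\phi$ and using \eqref{eq:coercive} gives
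\[
\|\sigma'\|\leq C\big(\|N(\sigma)'\|+\|h'\|+\|\kappa'\|\big).
\]
If $N(\sigma_n)\to r$ in $\cX$, it follows that $\sigma_n$ is Cauchy in $L^2$ and bounded in $\cX$. It converges uniformly to some $\sigma\in\cX$, and $N(\sigma)=r$. The range is therefore closed, and $N$ is onto. Smooth dependence follows from the implicit function theorem.
\end{proof}

\subsection{Indices of the uniform streams}

For $M>0$ and $0<\theta_1<\pi/2$, let
\[
\cO=\{\tau\in\cX:\ \|\tau\|_\cX<M,\ \|\cH\tau\|_{L^\infty}<\theta_1\}.
\]
On $\overline\cO$ the function $w$ is bounded below by a positive constant. Given $\tau\in\overline\cO$, define $h$ and $\kappa$ by \eqref{eq:hk}, and put $T_\lambda\tau=N^{-1}(\Pi\tau)$.

\begin{lemma}\label{lem:index}
The map $(\lambda,\tau)\mapsto T_\lambda\tau$ is smooth and compact, and its fixed points are the periodic solutions in $\overline\cO$. If $\log d_\pm\in\cO$, these constants are isolated fixed points of $T_0$, each with Leray--Schauder index $1$ or $-1$.
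\end{lemma}

\begin{proof}
Since $\cK$ gains a derivative, $(h,\kappa)$ ranges over a bounded subset of $H^2\times H^2$. Compactness and smoothness follow from Lemma \ref{lem:solve}. The equation $N(\tau)=\Pi\tau$ is \eqref{eq:RH}.

The kernel of $1-DT_0(\log d)$ consists of the solutions of the linearisation of \eqref{eq:B} at $\log d$. In the direction $\dot\tau$ we have $\dot w=d\,\cK\dot\tau$ and $\dot I=-d^{-1}\cK\dot\tau$. The linearisation thus has symbol
\[
\frac1d\Big(i\nu\tanh k+d^3\,\frac{\tanh k}k-1\Big).
\]
Its imaginary part is nonzero for $k\neq0$, and its value at $k=0$ is nonzero for $d\neq1$. The Leray--Schauder index formula \cite[\S8]{De} now applies.
\end{proof}

\section{A priori estimates}\label{sec:estimates}

\subsection{Bounds on the depth}

The first estimate is independent of $\nu$. It uses a comparison with uniform streams, in the manner of Keady and Norbury \cite{KN}.

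\begin{lemma}\label{lem:depth}
Every periodic solution and every bore satisfies
\[
\frac1{2S}\leq w\leq\sqrt{2S},\qquad|\Omega|+|\Omega'|\leq C\quad\text{for }0\leq\psi\leq\tfrac12,
\]
where $C$ depends only on an upper bound for $S$.
\end{lemma}

\begin{proof}
At an extremum of $w$ we have $\theta=0$, so $w^2+wq^2<2S$. This bounds a maximum. At a global minimum, the maximum principle gives $Y\geq\psi\min w$ in $\Sigma$, with equality at the point in question. Hence $1/q=Y_\psi\leq w$ there, and so $1/w<2S$. If the supremum or infimum of a bore is not attained, it equals $d_-$ or $d_+$, and these obey the same bounds.

It follows that $\psi/(2S)\leq Y\leq\psi\sqrt{2S}$. On the bed $e^\Omega=Y_\psi$, so $\Omega$ is bounded there. Finally $|\im\Omega|<\pi/2$ in $|\psi|<1$, and the interior gradient estimate bounds $\Omega'$ for $|\psi|\leq\frac12$.
\end{proof}

\subsection{Exclusion of stagnation and overturning}

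The viscous term bounds the slope from above. The flow angle therefore ranges over an interval of length less than $\pi$, and a classical argument \cite[Ch.~VII]{Zy} gives a little integrability for $q$ and $1/q$. Monotonicity of $\Theta$ improves this to continuity.

\begin{theorem}\label{thm:apriori}
There is $C_0=C_0(S,\nu)$, independent of $L$, $\chi$ and $\lambda$, such that every periodic solution satisfies
\begin{equation}\label{eq:bounds}
|\tau|\leq C_0,\qquad|\tan\theta|\leq C_0,\qquad\|\tau'\|_2+\|\theta'\|_2\leq C_0 .
\end{equation}
\end{theorem}

\begin{proof}
All constants depend only on $S$ and $\nu$.

\emph{Step 1: integrability.} By Lemma \ref{lem:depth} and $I>0$, we have $h\leq h_0:=S\sqrt{2S}/\nu$. So $\theta$ takes values in $(-\pi/2,\arctan h_0]$. Let $\bar\theta$ be the midpoint of this interval, and let $\beta<\pi/2$ be half its length. Choose $1<p<2$ with $p\beta<\pi/2$. On the top,
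\[
\re e^{\pm p(\Omega-i\bar\theta)}\geq e^{\pm p\tau}\cos p\beta .
\]
Lemmas \ref{lem:sector} and \ref{lem:depth} give $\|e^{\pm\tau}\|_p\leq C$. By \eqref{eq:wI}, $\|w'\|_p+\|I'\|_p\leq C$. Also $\|I\|_1\leq\|e^{-\tau}\|_1$, so $I$ is bounded. Hence $h$ and $\kappa$ are bounded, and $\|h'\|_p+\|\kappa'\|_p\leq C$.

For $0<\epsilon\leq1$ write $\Delta g=g(\cdot+\epsilon)-g$. Then $\|\Delta h\|_p\leq C\epsilon$ and $|\Delta h|\leq C\epsilon^{1-1/p}$, and likewise for $\kappa$. Interpolating, we obtain
\begin{equation}\label{eq:Dh}
\|\Delta h\|_2+\|\Delta\kappa\|_2\leq C\epsilon^{m},\qquad m=\frac32-\frac1p\in\Big(\frac12,1\Big).
\end{equation}

\emph{Step 2: differences.} Put $A=1+2h_0$ and $\alpha=\arctan A$. By \eqref{eq:RH} and \eqref{eq:Theta},
\[
\Delta\theta=a\,\Delta\tau+r,\qquad0\leq a\leq A,\qquad|r|\leq|\Delta h|+A|\Delta\kappa| .
\]
On the top, the admissible function $G=\Delta\Omega$ thus equals $(1+ia)\Delta\tau+ir$. The argument of $(1+ia)^2$ lies in $[0,2\alpha]$, so that
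\[
\re\big(e^{-i\alpha}G^2\big)\geq\tfrac12\cos\alpha\,|\Delta\tau|^2-Cr^2 .
\]
On the bed and the midline, $|G|\leq C\epsilon$. Lemma \ref{lem:sector} yields
\begin{equation}\label{eq:Dtau}
\|\Delta\tau\|_2+\|\Delta\theta\|_2\leq C\big(\epsilon+\|\Delta h\|_2+\|\Delta\kappa\|_2\big).
\end{equation}

\emph{Step 3: pointwise bounds.} Combining \eqref{eq:Dh} and \eqref{eq:Dtau} gives $\|\Delta\tau\|_2\leq C\epsilon^m$. As $m>\frac12$, the local form of the embedding $B^m_{2,\infty}(\R)\subset C^{m-1/2}(\R)$ gives
\[
|\tau(\phi_1)-\tau(\phi_2)|\leq C|\phi_1-\phi_2|^{m-1/2}\qquad\text{for }|\phi_1-\phi_2|\leq1 .
\]
By \eqref{eq:bedtop} and Lemma \ref{lem:depth}, $\tau$ is bounded. Then $\tan\theta=h-e^{2(\kappa-\tau)}$ is bounded as well. By \eqref{eq:wI}, the functions $h$ and $\kappa$ are now Lipschitz. Dividing \eqref{eq:Dtau} by $\epsilon$ gives the last bound in \eqref{eq:bounds}.
\end{proof}

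\subsection{Compactness and regularity}

Let $\cB$ be the set of admissible functions which satisfy \eqref{eq:bounds} and solve \eqref{eq:B} on the whole line. It is invariant under translation in $\phi$.

\begin{lemma}\label{lem:compact}
Suppose admissible functions $\Omega_n$ satisfy \eqref{eq:bounds} and solve \eqref{eq:B} on intervals exhausting $\R$. Then a subsequence converges locally uniformly on $\overline\Sigma$ to an element of $\cB$. Every element of $\cB$ is smooth on $\overline\Sigma$, with bounded derivatives of all orders.
\end{lemma}

\begin{proof}
The traces on the top are bounded in $C^{1/2}$. The first claim follows from the Arzel\`a--Ascoli theorem and the Poisson representation in $|\psi|<1$.

Let $\Omega\in\cB$. It is bounded in $C^{1/2}(\overline\Sigma)$, and $\Omega'$ is the Poisson integral of its locally square integrable boundary values. Differentiating \eqref{eq:RH} gives $\theta'-a\tau'=r$, with $a=\partial_r\Theta$ and $r=\partial_h\Theta\,h'-a\kappa'$.

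Suppose $\Omega$ is bounded in $C^{j,1/2}$ for some $j\geq0$. By \eqref{eq:wI}, so are $a$ and $r$. Fix $\phi_0$. Let $\Xi$ be holomorphic in $\Sigma$ with $\Xi(\phi_0)=0$ and bounded imaginary part, equal to $0$ on the bed and to $\arctan a$ on the top. By Schauder estimates, $\Xi$ is bounded in $C^{j,1/2}$ near $\phi=\phi_0$. The harmonic function $\im(\Omega'e^{-\Xi})$ vanishes on the bed and equals $re^{-\re\Xi}(1+a^2)^{-1/2}$ on the top. A second application of Schauder estimates bounds $\Omega'$ in $C^{j,1/2}$ near $\phi=\phi_0$, uniformly in $\phi_0$. We conclude by induction.
\end{proof}

\section{Heteroclinic solutions}\label{sec:hetero}

\subsection{The Lyapunov function}

\begin{definition}[Head]
The head of a solution of \eqref{eq:B} is
\begin{equation}\label{eq:head}
\cL=\frac{2S+w^2-I}{2w}=w+\frac{q^2}2+\frac{\nu\tan\theta}{w^2}.
\end{equation}
\end{definition}

The two expressions agree by \eqref{eq:B}. For a uniform stream, $\cL=b(d)$.

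\begin{lemma}\label{lem:Lyapunov}
Every solution of \eqref{eq:B} satisfies
\[
\cL'=-\frac{\nu w'\tan\theta}{w^3}=-\frac{\nu e^\tau\sin^2\theta}{w^3\cos\theta}\leq0 .
\]
If $\cL$ is constant, then $\Omega=\log d_-$ or $\Omega=\log d_+$.
\end{lemma}

\begin{proof}
The first expression in \eqref{eq:head}, together with \eqref{eq:wI}, gives $(w\cL)'=(w+\frac12q^2)w'$. The second then gives $w\cL'=-\nu w'\tan\theta/w^2$. If $\cL$ is constant, $\theta$ vanishes identically. So $\Omega$ is a real constant $\log d$, and $s(d)=S$.
\end{proof}

By \eqref{eq:jump}, every bore therefore has depth $d_-$ at $-\infty$ and depth $d_+$ at $+\infty$. Its head decreases from $b(d_-)$ to $b(d_+)$. We call $F=d_-^{-3/2}$ its Froude number.

\subsection{Gradient-like dichotomy}

\begin{theorem}\label{thm:dichotomy}
Every element of $\cB$ is either constant or a bore.
\end{theorem}

\begin{proof}
Let $\Omega\in\cB$. Its head is bounded and monotone, so it has limits at $\pm\infty$. If $\phi_n\to\infty$, then by Lemma \ref{lem:compact} a subsequence of $\Omega(\cdot+\phi_n)$ converges to an element of $\cB$ with constant head $\cL(+\infty)$. This element is $\log d_-$ or $\log d_+$. Since $b(d_-)\neq b(d_+)$, it does not depend on the sequence. Hence $\Omega$ converges uniformly in $\psi$ as $\phi\to\infty$, and likewise as $\phi\to-\infty$.

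If $\Omega$ is not constant, Lemma \ref{lem:Lyapunov} gives $\cL(-\infty)>\cL(+\infty)$, so the two limits differ. Lemmas \ref{lem:compact} and \ref{lem:reduction} show that the associated flow is a bore.
\end{proof}

\subsection{Detection of heteroclinics}

It remains to find a nonconstant element of $\cB$. We prevent convergence to a constant by prescribing the depth at one point, a device familiar from \cite{BNS}.

\begin{theorem}\label{thm:existence}
For every $\nu>0$ and $F>1$ there is a bore with Froude number $F$. Its limiting depths satisfy \eqref{eq:jump}, and
\[
\nu\int_\R\frac{\eta_x^2}{\eta^3}\dd x=\frac{(d_+-d_-)^3}{4d_-d_+}.
\]
\end{theorem}

\begin{proof}
Let $S=s(F^{-2/3})$. Consider a periodic solution with $\lambda=1$. Where $\chi=1$, the equation gives $\nu\tan\theta\leq-w^3/2$. By Lemma \ref{lem:depth} and Theorem \ref{thm:apriori}, it follows that $w'\leq-c_0$ there, with $c_0=c_0(S,\nu)>0$.

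For large $L$, choose $\chi$ equal to $0$ on $[-L/4,L/4]$ and equal to $1$ on some interval longer than $\sqrt{2S}/c_0$. Then there is no periodic solution for $\lambda=1$. For $\lambda=0$ the head is periodic and monotone, so the only periodic solutions are $\log d_\pm$. By Theorem \ref{thm:apriori} we can choose $\cO$ to contain all periodic solutions for $0\leq\lambda\leq1$.

We claim that one of them has $w(0)=1$. Otherwise $T_\lambda$ has no fixed points on the boundary of $\cO_-=\{\tau\in\cO:w(0)<1\}$, and $\deg(1-T_\lambda,\cO_-,0)$ is independent of $\lambda$. For $\lambda=1$ this degree is zero. For $\lambda=0$ the only fixed point in $\cO_-$ is $\log d_-$, so the degree is nonzero by Lemma \ref{lem:index}. This contradiction proves the claim.

Now let $L\to\infty$. Lemma \ref{lem:compact} yields $\Omega\in\cB$ with $w(0)=1$. Since $d_\pm\neq1$, it is not constant, and by Theorem \ref{thm:dichotomy} it is a bore. The integral identity follows from Lemma \ref{lem:Lyapunov} and \eqref{eq:jump}.
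\end{proof}

\section{Application to the inviscid limit}\label{sec:limit}

The results of this section hold for all bores, not only for those constructed above. We assume $0<\nu\leq1$. Constants do not depend on $\nu$.

\subsection{An averaged inequality}

Fix a smooth $\rho_0\geq0$ with integral $1$, supported in $[-1,1]$ and positive in $(-1,1)$. For $0<\delta\leq1$, let $\rho(\phi)=\delta\rho_0(\delta\phi)$ and $\langle g\rangle=\int\rho g\dd\phi$. The next lemma is a localised, viscous version of the flow force inequalities for inviscid waves; compare \cite{KN,Be}.

\begin{lemma}\label{lem:average}
For every bore and every $E\in[3/2,b(d_-)]$,
\[
\Big\langle S-2Ew+\frac32w^2\Big\rangle\leq C\Big(\delta^2+\nu\delta+\sup_{|\phi|\leq1/\delta}|\cL-E|\Big),\qquad\langle X_\phi\rangle\leq C .
\]
Here $X_\phi$ is evaluated on the top, and $C$ depends only on an upper bound for $S$.
\end{lemma}

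\begin{proof}
By \eqref{eq:head} we have $0<I=2S+w^2-2w\cL\leq4S$. The functions $Y$ and $\int_0^\psi\re e^{-\Omega}$ are harmonic, vanish on the bed, and are bounded by $C$. On the top their values are $w$ and $I$, and their $\psi$-derivatives are $X_\phi$ and $u$. Green's identity with the test function $\rho(\phi)\psi$ gives
\[
\langle X_\phi\rangle=\langle w\rangle+O(\delta^2),\qquad\langle u\rangle=\langle I\rangle+O(\delta^2).
\]
Since $\int_0^1Y_\psi^2\dd\psi\geq w^2$, we also have
\[
\langle wX_\phi\rangle=\iint_\Sigma\Big(\rho|\nabla Y|^2-\frac12\rho''Y^2\Big)\geq\langle w^2\rangle-C\delta^2 .
\]
Multiplying the second expression in \eqref{eq:head} by $X_\phi=e^\tau\cos\theta>0$ yields
\[
\cL X_\phi=wX_\phi+\tfrac12u-\nu(1/w)'.
\]
We average this identity. Up to the stated errors, the result is $E\langle w\rangle\geq\langle w^2\rangle+\frac12\langle I\rangle$. Substituting $\frac12I=S+\frac12w^2-w\cL$ completes the proof.
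\end{proof}

\subsection{Weak bores are undular}

We need Kolmogorov's inequality for conjugate functions \cite[Theorem 4.2]{Du}, transferred from the disc to $\Sigma$. Let $G$ be admissible, and let $\mu$ be the harmonic measure at a point $\zeta_0$ of the midline, as given by \eqref{eq:Poisson}. Then, with an absolute constant $C$,
\begin{equation}\label{eq:Kolmogorov}
\Big(\int|G|^{3/4}\dd\mu\Big)^{4/3}\leq C\Big(|G(\zeta_0)|+\int|\im G|\dd\mu\Big).
\end{equation}

\begin{theorem}\label{thm:weak}
There are $F_0>1$ and $\nu_0>0$ such that every bore with $F\leq F_0$ and $\nu\leq\nu_0$ satisfies
\[
|\eta_x|\leq1,\qquad|\cL_x|\leq C\nu,\qquad\int_\R|\eta_x|\dd x\geq\frac{b(d_-)-b(d_+)}{C\nu}.
\]
Fix $F\in(1,F_0]$ and $E\in(b(d_+),b(d_-))$. Consider bores with $\nu\to0$, translated so that $\cL(0)=E$. Along a subsequence their surfaces converge in $C^1_{\mathrm{loc}}$ to the nonconstant surface of a steady inviscid wave with head $E$ and flow force $S$.
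\end{theorem}

\begin{proof}
\emph{Step 1: $w\to1$ uniformly as $(F,\nu)\to(1,0)$.} We have $3/2<\cL\leq b(d_-)$, and $b(d_-)\to3/2$. Lemma \ref{lem:average} with $E=3/2$ and $\delta\leq\frac12$ gives
\[
\int_{\phi_0-1}^{\phi_0+1}(w-1)^2\dd\phi\leq C\Big(\delta+\nu+\frac{b(d_-)-3/2}{\delta}\Big)
\]
for every $\phi_0$. So these integrals tend to zero uniformly.

Where $w'<0$ and $w\leq7/5$, equation \eqref{eq:head} gives $q^2\geq1/5$, and hence $w'\geq-3$. Let $0<\epsilon\leq2/5$. If $w(\phi_0)\geq1+\epsilon$, it follows that $w\geq1+\epsilon/2$ on $[\phi_0,\phi_0+\epsilon/6]$. If $w(\phi_0)\leq1-\epsilon$, then $w\leq1-\epsilon/2$ on $[\phi_0-\epsilon/6,\phi_0]$. Both are eventually impossible.

We may thus assume $|w-1|\leq1/10$, $\cL\leq8/5$ and $\nu\leq1/10$. Then
\begin{equation}\label{eq:curve}
\frac25\leq\frac{q^2}2+\frac{\nu\tan\theta}{w^2}\leq\frac7{10}.
\end{equation}

\emph{Step 2: integrability of $1/q$.} Where $q\leq\frac12$, inequality \eqref{eq:curve} gives $\nu\tan\theta\geq1/5$, and so $\pi/3<\theta<\pi/2$. Therefore
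\[
\re e^{3(\Omega-5\pi i/12)}\geq2^{-1/2}e^{3\tau}-16
\]
everywhere on the top. By Lemma \ref{lem:sector}, $\|1/q\|_3\leq C$.

\emph{Step 3: a uniform H\"older bound.} Put $t=\nu\tan\theta/w^3$, so that $|t|\leq C(1+q^2)$. Differentiating \eqref{eq:head} and using $\cL'=-tw'$, we find
\[
q^2\tau'-\frac{\nu}{w^2\cos^2\theta}\,\theta'=(1-t)w',\qquad|w'|\leq\frac1q .
\]
Where $q\geq\frac12$, solving for $\tau'$ shows that $\tau'\theta'\geq-C|\theta'|$. Where $q\leq\frac12$ we have $\cos^2\theta/\nu\leq25\nu$, and solving for $\theta'$ shows that $\tau'\theta'\geq-C|\tau'|/q$.

The admissible function $G=(\Omega')^2$ thus satisfies $\im G\geq-C(1+1/q)|\Omega'|$ on the top. On the midline $|G|\leq C$, and $\int\im G\dd\mu=\im G(\zeta_0)$. Let $\Lambda$ be the $L^{3/2}(\mu)$ norm of $\Omega'$. H\"older's inequality and Step 2 give $\int|\im G|\dd\mu\leq C(1+\Lambda)$. By \eqref{eq:Kolmogorov}, $\Lambda^2\leq C(1+\Lambda)$. Hence $\|\tau'\|_{3/2}+\|\theta'\|_{3/2}\leq C$. In view of \eqref{eq:bedtop}, the traces $\tau$ and $\theta$ are bounded in $C^{1/3}$.

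\emph{Step 4: conclusion.} By Step 3, these bores and their translates are precompact for locally uniform convergence on $\overline\Sigma$. By Step 1, any limit as $(F,\nu)\to(1,0)$ has $w=1$. It then has $Y=\psi$ and $\Omega=0$. Hence $\sup|\Omega|\to0$, which gives $|\eta_x|\leq1$ for suitable $F_0$ and $\nu_0$. The other two bounds follow from $\cL_x=-\nu\eta_x^2/\eta^3$.

For fixed $F$ and $\nu\to0$, the same compactness gives a limit $\Omega$ with $|\theta|\leq\pi/4$ and
\[
w+\tfrac12q^2=E,\qquad\tfrac12(w^2+wq^2+I)=S .
\]
This is a steady inviscid wave. If its surface were flat, it would be a uniform stream with flow force $S$. Its head would then be $b(d_\pm)\neq E$.
\end{proof}

\subsection{Strong bores break}

Let $E_*=b(\sqrt{2S})$. Since $1<d_+<\sqrt{2S}$, we have $E_*>b(d_+)$. Using $2S=d_-^2(1+2F^2)$, one finds that
\[
E_*<b(d_-)\quad\Longleftrightarrow\quad3+\frac2{F^2}<\sqrt{1+2F^2}.
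\]
This holds for all $F\geq2.3$.

\begin{theorem}\label{thm:strong}
Fix $F\geq2.3$ and $0<\epsilon<\frac12(b(d_-)-E_*)$. There is $\ell>0$ such that, for every $\nu\in(0,1]$ and every bore with Froude number $F$, the interval
\[
\{x:\ E_*+\epsilon\leq\cL(x)\leq b(d_-)-\epsilon\}
\]
has length at most $\ell$. In particular $\sup|\eta_x|\geq c\nu^{-1/2}$, with $c=c(F)>0$.
\end{theorem}

\begin{proof}
By the bound on $\langle X_\phi\rangle$ in Lemma \ref{lem:average}, it suffices to bound the length in the variable $\phi$. Suppose this length tends to infinity along a sequence of bores. Their heads are monotone and bounded. After translating and passing to a subsequence, $\cL_n$ therefore converges locally uniformly to a constant $E\in(E_*,b(d_-))$. Let $d\in(d_-,1)$ solve $b(d)=E$.

We first find a point where the depth exceeds $d$. The function $S-2Ew+\frac32w^2$ is decreasing for $w\leq1$, and at $w=d$ it equals $S-s(d)>0$. Choose $\gamma>0$ with $d+2\gamma<1$ such that it is at least $\gamma$ for $w\leq d+2\gamma$. Apply Lemma \ref{lem:average} with a small fixed $\delta$. For large $n$ it yields a point in $[-1/\delta,1/\delta]$ at which $w_n>d+2\gamma$. After a bounded translation this point is $0$. We now drop the index $n$.

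Next we touch the surface from above. Let $0<\beta<1$, and let $\phi_1$ be a point at which $w-\gamma\cosh\beta\phi$ attains its maximum $M$. Then $M>d+\gamma$ and $w(\phi_1)\in[d+\gamma,\sqrt{2S}]$. Moreover $|\phi_1|$ is bounded independently of $n$. The maximum principle in $\Sigma$ gives
\[
Y\leq M\psi+\gamma\cosh(\beta\phi)\,\frac{\sin\beta\psi}{\sin\beta},
\]
with equality at $(\phi_1,1)$. At that point we thus have $Y_\psi\geq w\beta\cot\beta$ and $|w'|\leq\beta w$. It follows that $q\leq\tan\beta/(\beta w)$ and $|\tan\theta|\leq\tan\beta$. By \eqref{eq:head} and the convexity of $b$,
\[
\cL(\phi_1)\leq b(w(\phi_1))+C\beta\leq\max\{b(d+\gamma),E_*\}+C\beta .
\]
For small $\beta$ the right hand side is less than $E$. This contradicts $\cL_n\to E$.

Finally, the integral of $\nu\eta_x^2/\eta^3$ over the interval equals $b(d_-)-E_*-2\epsilon>0$. Together with Lemma \ref{lem:depth}, this gives the bound on the slope.
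\end{proof}

\begin{remark}
We have $E_*-b(d_+)\leq\sqrt{2S}-d_+\leq d_+^{-2}$. As $F\to\infty$, this is a fraction $O(F^{-2})$ of the total loss $b(d_-)-b(d_+)$. A strong bore therefore loses almost all of this head at the front, as anticipated in \cite{BL}. The theorem is a viscous counterpart of the lower bounds on the flow force of inviscid waves in \cite{Lo}.
\end{remark}

\section{Surface drag}\label{sec:drag}

We return to Example \ref{ex:drag}. In \eqref{eq:steady} we now take $f=0$, and $P=\nu\eta_x$ on the surface. Bernoulli's law replaces \eqref{eq:B} by
\begin{equation}\label{eq:D}
\nu\tan\theta+\tfrac12q^2+w=E,\qquad|\theta|<\pi/2,
\end{equation}
for a constant $E$. For $E>3/2$, we now let $d_-<1<d_+$ be the roots of $b(d)=E$.

\begin{theorem}\label{thm:drag}
For every $\nu>0$ and $E>3/2$, equation \eqref{eq:D} has a bore with depth $d_\pm$ at $\pm\infty$. In particular, every upstream Froude number greater than $1$ occurs.
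\end{theorem}

\begin{proof}
Replace $E$ by $E_\lambda=(1-\lambda\chi)E$. The forced equation has the form \eqref{eq:RH}, with
\[
h=\frac{E_\lambda-w}{\nu}\leq\frac E\nu,\qquad\kappa=-\frac12\log2\nu .
\]
Sections \ref{sec:functional}--\ref{sec:hetero} use the specific form of \eqref{eq:hk} in four further places, which we check in turn.

First, the argument of Lemma \ref{lem:depth} gives $(2E)^{-1/2}\leq w\leq E$. Theorem \ref{thm:apriori} and Lemma \ref{lem:compact} then follow as before.

Second, the linearisation at $\log d$ has symbol $i\nu\tanh k+dk^{-1}\tanh k-d^{-2}$. It does not vanish for real $k$ when $d\neq1$.

Third, a Lyapunov function is given by $\widetilde\cL=\frac12w^2-Ew-\frac12I$. Indeed, \eqref{eq:wI} and \eqref{eq:D} give $\widetilde\cL'=-\nu w'\tan\theta$. On constants $\widetilde\cL$ equals $\frac12d^2-Ed-1/(2d)$. The derivative of this expression is $b(d)-E$, which is negative on $(d_-,d_+)$. So $\widetilde\cL$ is larger at $d_-$ than at $d_+$.

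Fourth, where $\lambda\chi=1$ we have $\nu\tan\theta\leq-w$, and hence $w'\leq-c_0<0$.

The proofs of Theorems \ref{thm:dichotomy} and \ref{thm:existence} now produce the bore.
\end{proof}

\end{document}
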